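# Finite-time cavitation for the compressible Navier–Stokes equations with degenerate viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the unforced three-dimensional compressible Navier–Stokes equations, with viscosities $\alpha\rho^\delta$ and $\beta\rho^\delta$, that start from a uniformly positive density and form a vacuum at an interior point in finite time. The density stays bounded. The condition on $(\alpha,\beta,\delta)$ is explicit, and the threshold is sharp for radial flows. For linear viscosities it reads $\beta>2\alpha$. The same construction gives cavitation from data of limited regularity for all $\delta>0$ and all positive bulk viscosities. This includes the viscous shallow water equations.

## 1. Introduction

Consider
$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho U)=0,\\
&(\rho U)_t+\operatorname{div}(\rho U\otimes U)+\nabla P
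=\operatorname{div}\big(\alpha\rho^\delta(\nabla U+\nabla U^{\top})\big)+\nabla(\beta\rho^\delta\operatorname{div}U)
\end{aligned}\tag{1.1}
$$
in dimension $d\ge2$. Throughout,
$$P=A\rho^\gamma,\qquad A,\alpha,\delta>0,\qquad 2\alpha+d\beta>0,\qquad \gamma>\max\{1,\delta\}.$$
The domain is either $\mathbb R^d$, with far-field state $(\rho_\infty,0)$ and $\rho_\infty>0$, or a ball with the no-slip condition. A basic question, emphasized in [2, 9], is whether a regular flow can implode ($\rho\to\infty$) or cavitate ($\rho\to0$) in finite time.

### Known results

For $\delta=1$ and $\beta=0$, Cao, Li and Zhu [1] proved global regularity for large radial data outside a ball. Chen, Zhang and Zhu [2] included the origin, for $d=2$ and for $d=3$ with $\gamma<3$. See Huang, Meng and Zhang [3] for bounded domains, and [4, 5, 6] for other exponents and for swirl. These works use the Bresch–Desjardins (BD) relation $\beta=2\alpha(\delta-1)$. For $d=2$ and $\frac12\le\delta\le1$, K. Li [7] removed that relation and proved that all radial $H^3$ data with uniformly positive density give global solutions.

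Implosion does occur in three dimensions, both for constant viscosities [8] and for a range of exponents $\delta>0$ [9].

Much less is known about cavitation. Hoff and Smoller [10] excluded it in one dimension for constant viscosity. For superlinear BD viscosities, Huang and B. Li [11] constructed solutions whose density vanishes on the wall of a ball. In their setting no vacuum forms in the interior. To my knowledge, no solution of (1.1) was known to develop an interior vacuum from smooth data with positive density.

### New results

**Theorem 1 (smooth cavitation).** *Let $d=3$ and*
$$\frac{4\alpha\delta}{2\alpha+\beta}<\min\{1,\,3\delta-2\}.\tag{1.2}$$
*There are radial data with $\inf\rho_0>0$ and $\rho_0-\rho_\infty,\ U_0\in C_c^\infty(\mathbb R^3)$, and a time $T<\infty$, such that the solution of (1.1) is smooth on $[0,T)\times\mathbb R^3$ and*
$$\sup_{[0,T)\times\mathbb R^3}\rho<\infty,\qquad \lim_{t\uparrow T}\rho(t,0)=0.$$

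Condition (1.2) holds for every $\delta>2/3$ once $\beta/\alpha$ is large. Theorem 1 is the case $d=3$, $n=2$ of a more general statement. Put
$$\chi=\frac{2\alpha+d\beta}{2\alpha+\beta}\in(0,d),\qquad n_*=\frac{\delta\chi}{\max\{1,\ 1+d(\delta-1)/2\}}.$$

**Theorem 2.** *Let $0<n\le2$ and $n<n_*$. There are radial data on $\mathbb R^d$ such that $U_0\in C_c^\infty$ and $\rho_0$ is a smooth positive function of $|x|^n$, equal to $\rho_\infty$ for large $|x|$, whose solution exists on a finite interval $[0,T)$ and satisfies*
$$C^{-1}\le\frac{\rho(t,x)}{\min\{1,\ |x|+\ell(t)\}^{dn/(\delta\chi-n)}}\le C,\qquad \ell(t)\downarrow0\ \text{ as }t\uparrow T.\tag{1.3}$$
*The solution is smooth for $x\ne0$, and everywhere if $n=2$. If $\gamma+1\ne2\delta$, the same holds in any ball, with data that are constant near the wall.*

Two cases relate directly to the results above.

* For the system of [1, 2] we have $n_*=1$. Taking $d=3$ and $\frac12<n<1$ gives $H^2$ data that cavitate. So the additional hypothesis $\nabla\rho_0\in L^\infty$ in [2, Theorem 2.3] cannot be dropped.
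* For Marche's shallow water model [12] ($d=\gamma=2$, $\delta=1$, $\beta=2\alpha$) we have $n_*=\frac32$. A dry point can therefore form from a positive $C^{1,\vartheta}$ depth for every $\vartheta<\frac12$, although radial $H^3$ data are global [7].

The threshold (1.2) is sharp in the following sense.

**Theorem 3.** *Let $(\rho,U)$ be a smooth radial solution with positive density in a three-dimensional ball, on $[0,T)$ with $T<\infty$.*

*(a) Suppose $\min\{1,3\delta-2\}\le\frac{4\alpha\delta}{2\alpha+\beta}<2$ and $\rho$ is bounded. Then the mean density of the balls centred at the origin has a uniform positive lower bound.*

*(b) Suppose $\delta=1$, $0<\beta\le2\alpha$ and $\rho$ is bounded. Then the solution extends smoothly past $T$.*

*(c) If $\gamma\le7/6$, the boundedness assumption in (b) holds automatically.*

Thus, for $\delta=1$, $\beta>0$ and any $\gamma>1$, a smooth radial flow in a ball can break down with bounded density **if and only if $\beta>2\alpha$**. If moreover $\gamma\le7/6$, all such flows are global if and only if $\beta\le2\alpha$. We make no claim about constant viscosities, or about the stability of the solutions constructed.

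### The mechanism

Neglect inertia and pressure, and dilate the fluid near the origin by a factor $J$. By (2.4) below, this multiplies relative density variations by $J^{\delta\chi}$. A density well of the form $1+|x|^n$ therefore becomes narrower as it expands, provided $n<\delta\chi$. This gives a family of static profiles that converges to a profile with vacuum. We drive the true solution along this family with an outer flow, chosen so that inertia stays negligible in the core.

The matching to a Laguerre mode follows the idea of Herrero and Velázquez [13] for type II blow-up in the heat equation. The topological shooting argument is in the spirit of [13, 14]. Identity (2.4) is a weighted form of the BD effective velocity equation [15]. A two-dimensional version appears in [7].

## 2. Lagrangian equations

**Scaling.** If $(\rho,U)$ solves (1.1) and $c_3=c_0c_1^{\delta-1}c_2^2$, then $(c_1\rho,\ c_3c_2^{-1}U)(c_3t,c_2x)$ solves (1.1) with parameters
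$$c_0\alpha,\qquad c_0\beta,\qquad c_0^2c_2^2c_1^{2\delta-1-\gamma}A.$$
We may thus assume $2\alpha+\beta=1$. It also suffices to prove Theorem 2 for one value of $A$ and one far-field density, or one radius.

Set
$$\theta=\rho^\delta,\qquad \Pi=\frac{dP}{d\theta}=\frac{\gamma A}{\delta}\rho^{\gamma-\delta},\qquad k=2(d-1)\alpha\delta=\delta(d-\chi)\in(0,d\delta).$$
For $U=u(t,r)x/r$, the momentum equation is
$$\rho(u_t+uu_r)+P_r=(\theta\operatorname{div}U)_r-\frac k\delta\,\frac{\theta_ru}r.\tag{2.1}$$

Label the particle at radius $X(t,y)$ by $y^d=d\int_0^X\rho r^{d-1}dr$. Time derivatives are now taken at fixed $y$, and we write $\partial=y\partial_y$. Define
$$J=\frac Xy,\quad w=\frac uX=\frac{J_t}J,\quad R=\frac{J^{-d}}\rho,\quad N=\frac{\partial\theta}\theta,\quad g=y^{1-n}J^k\theta_y.\tag{2.2}$$
Here $J^{-d}$ is the mean density inside radius $X$. Since $\rho X^{d-1}X_y=y^{d-1}$, we have $\partial=R\,r\partial_r$ and
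$$\partial J=(R-1)J,\qquad \partial R=R\big(d(1-R)-N/\delta\big).\tag{2.3}$$

We use (2.1) in two forms. First, multiply it by $\delta X^kX_y$ and use $\theta_t=-\delta\theta\operatorname{div}U$. This gives
$$(X^k\theta_y)_t+\delta y^{d-1}X^{k+1-d}u_t+\delta X^kP_y=0.$$
Since $u_t=X(w_t+w^2)$, this is equivalent to
$$(g+\delta\tau w)_t=\delta(k+1-d)\tau w^2-\delta\Pi g,\qquad \tau=y^{2-n}J^{k+2-d}.\tag{2.4}$$

Second, insert $\operatorname{div}U=dw+rw_r$ in (2.1) and multiply by $rR^2/\theta$. This gives
$$\mathcal Pw=-NR\Pi,\qquad \mathcal Pf:=D(f_t+wf)-\mathcal Lf,\qquad \mathcal L:=\partial^2+B\partial+\chi NR,\tag{2.5}$$
where
$$D=y^2J^{2+d(\delta-1)}R^{1+\delta},\qquad B=dR+N-\frac{\partial R}R=d(2R-1)+\Big(1+\frac1\delta\Big)N.$$

**Local theory.** We use the standard local theory away from vacuum (compare [16]) in the following form. The vector fields $\mathbf X=J\mathbf y$ and $\mathbf U=\mathbf X_t$ satisfy
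$$\mathbf U_t=\operatorname{div}\big(\mathbb A(\nabla\mathbf X)\nabla\mathbf U-(P-P(\rho_\infty))\operatorname{cof}\nabla\mathbf X\big),\qquad \rho=1/\det\nabla\mathbf X,$$
where $\mathbb A$ is smooth and strongly elliptic. Fix $0<\vartheta<\min\{n,1\}$. On a time interval of length $t_0$, the increment $\int_0^t\nabla\mathbf U$ of $\nabla\mathbf X$ is $O(t_0^{1/2})$ in $C^{\vartheta,\vartheta/2}$.

Schauder estimates [17] and a contraction argument therefore give a unique local solution with $(1+y^2)^2\mathbf U\in C^{1+\vartheta,(1+\vartheta)/2}$. It is radial and depends continuously on the data. It can be continued as long as $u$ is bounded and $\rho,1/\rho$ are bounded in $C^\vartheta$. Indeed, interpolation then bounds $\nabla\mathbf X$ in $C^{\vartheta,\vartheta/2}$, and the linear estimate applies.

Smoothness of the data is propagated, both globally and locally in $y>0$. By (2.4), $\rho$ has one more derivative than $w$, and Schauder estimates return that derivative to $\nabla\mathbf U$. Finally, (2.4) shows that for our data $(1+y)^{n+1}g$ is continuous in $L^\infty$ with respect to time and the data.

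## 3. Static profiles and barriers

The hypothesis $n<n_*$ says exactly that
$$b:=\frac n{\delta\chi}<1,\qquad p:=2-b\big(2+d(\delta-1)\big)>0.$$
Note that $d\delta b=n+kb$ and $p=2-n+b(d-2-k)$.

At a fixed time, the density is determined by $g$ and $\theta(0)$ through
$$\theta_y=g\,y^{n-1}J^{-k},\qquad J^d=d\,y^{-d}\int_0^y\theta^{-1/\delta}z^{d-1}dz.\tag{3.1}$$
We define the core scale $\lambda$ by $J(0)=\lambda^{-b}$, and put $\omega=y/(y+\lambda)$.

Bars denote the solution of (3.1) with $g\equiv1$ and $\lambda=1$, and the quantities built from it. Near $0$ it is obtained by contraction among holomorphic functions of $y^n$. It is global: $\bar\theta$ increases, so $\bar\theta_y\le y^{n-1}\bar\theta^{k/(d\delta)}$, and $k<d\delta$. For $g\equiv1$ and general $\lambda$, the solution is $J=\lambda^{-b}\bar J(y/\lambda)$.

**Lemma 4.** *(i) As $z\to\infty$, we have $\bar R(z)\to R_*:=1-b$, $\bar N(z)\to N_*:=d\delta b$, and $z^{-p}\bar D(z)\to D_*>0$.*

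*(ii) Suppose (3.1) holds on $(0,Y]$ with $|g-1|\le\varepsilon$. Then $R$, $N$, $\lambda^bJ$ and $\lambda^{-p}D$ equal $1+o(1)$ times their barred versions at $y/\lambda$, as $\varepsilon\to0$, uniformly in $y,\lambda,Y$. In particular, for small $\varepsilon$,*
$$R\approx1,\qquad N\approx\omega^n,\qquad J\approx(y+\lambda)^{-b}.$$

*Proof.* By scaling, take $\lambda=1$. Let $M=y^nJ^{-k}/\theta$. Then $N=gM$, $J=y^{-b}(MR^{-\delta})^{b/n}$, and
$$\partial R=R\big(d(1-R)-gM/\delta\big),\qquad \partial M=M\big(n+k(1-R)-gM\big).$$
For $g=1$ this is a Lotka–Volterra system with equilibrium $(R_*,N_*)$. Put
$$E=k\delta(R-R_*\log R)+M-N_*\log M,\qquad x_1=R-R_*,\quad x_2=M-N_*.$$
Then
$$\partial E=-(kd\delta\,x_1^2+2kx_1x_2+x_2^2)-(g-1)M(kx_1+x_2).$$
The quadratic form is positive definite because $0<k<d\delta$. The function $E$ is proper on the open quadrant, with its minimum at the equilibrium. This proves (i).

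Fix a small sublevel set of $E$ around the equilibrium. The barred orbit lies in its interior at some $y=Z$. On $(0,Z]$, assertion (ii) follows from Gronwall's inequality applied to (3.1). For small $\varepsilon$, the perturbed orbit therefore also lies in the set at $y=Z$. It cannot leave afterwards, since $\partial E<0$ on the boundary. As the set can be taken arbitrarily small, (ii) follows. ∎

Let $B_*=dR_*+N_*$. For $\chi'\in(0,d)$, the polynomial
$$\zeta^2-B_*\zeta+\chi'N_*R_*$$
has two distinct positive roots, since its discriminant exceeds $(dR_*-N_*)^2$. The smaller root increases strictly with $\chi'$. From now on $\zeta$ denotes the smaller root for $\chi'=\chi$, and
$$\nu=(B_*-2\zeta)/p>0.$$
Fix $0<\sigma<\min\{p/7,\ \zeta/3,\ p\nu\}$ so small that $\zeta\pm\sigma$ are the smaller roots for some $0<\chi_-<\chi<\chi_+<d$.

**Lemma 5.** *There are positive functions $\varphi_\pm(z)\approx(1+z)^{-\zeta\mp\sigma}$, equal to $z^{-\zeta\mp\sigma}$ for large $z$, such that, with $\omega=z/(1+z)$,*
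$$\mp\bar{\mathcal L}\varphi_\pm\ge c\,\omega^n\varphi_\pm,\qquad |\partial\varphi_\pm|\le C\omega^n\varphi_\pm.$$

*Proof.* Consider the Riccati equation
$$\partial f=\bar Rf(f-d)+\bar N(\chi_\pm-f).$$
The interval $[0,\chi_\pm]$ is forward invariant, and on it $\partial f\le\chi_\pm\bar N$. Solve with $f(z_1)=0$ and let $z_1\to0$. This gives a solution on $(0,\infty)$ with $0\le f\le\min\{\chi_\pm,Cz^n\}$.

As $z\to\infty$, the right side converges to a quadratic in $f$ that is positive at $0$ and negative at $\chi_\pm$. So $f$ converges to the zero between these points. Consequently $H=\bar Rf$ satisfies $H\to\zeta\pm\sigma$ and $\partial H\to0$.

For $\varphi=\exp(-\int_0^zH\,dz'/z')$, the formula for $B$ gives
$$\bar{\mathcal L}\varphi/\varphi=-\partial H+H^2-\bar BH+\chi\bar N\bar R=(\chi-\chi_\pm)\bar N\bar R.$$
Now interpolate between $H$ and its limit on $[z_0,2z_0]$, and set it equal to the limit beyond $2z_0$. For large $z_0$ this changes the last expression by an arbitrarily small amount, in a region where $\bar N\bar R\approx1$. A constant multiple of the resulting $\varphi$ has the stated properties. ∎

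## 4. The trapped regime

### 4.1 Similarity variables

The singular time will be $T=1$. Set
$$s=-\log(1-t),\qquad \xi=e^{s/p}y,\qquad \Lambda=e^{s/p}\lambda,\qquad W(s,\xi)=e^{-s}w.$$
Then $\partial=\xi\partial_\xi$, and (2.5) becomes
$$W_s=(e^sD)^{-1}\big(\mathcal LW-e^{-s}NR\Pi\big)-W-\tfrac1p\partial W-W^2.\tag{4.1}$$
Outside the core, its linear part is modelled by
$$\mathcal A=D_*^{-1}\xi^{-p}(\partial^2+B_*\partial+\chi N_*R_*)-1-\tfrac1p\partial.$$
With $x=D_*\xi^p/p^2$, a direct computation gives
$$\mathcal A(\xi^{-\zeta}f(x))=\xi^{-\zeta}\big(xf''+(1+\nu-x)f'-(1-\zeta/p)f\big).$$
Let $L_l^{(\nu)}$ be the Laguerre polynomials, which form an orthogonal basis of $L^2(x^\nu e^{-x}dx)$. Define
$$\psi_l=\xi^{-\zeta}\frac{L_l^{(\nu)}(x)}{L_l^{(\nu)}(0)},\qquad j=\lfloor\zeta/p\rfloor,\qquad \mu=j+1-\zeta/p\in(0,1].$$
Then $\mathcal A\psi_l=(j-l-\mu)\psi_l$, so $\psi_j$ is the first decaying mode.

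Choose $\psi_0^*,\dots,\psi_j^*\in C_c^\infty(1,2)$ dual to $\psi_0,\dots,\psi_j$ with respect to $d\xi$. For a solution, define
$$a(s)=\int W\psi_j^*\,d\xi,\qquad q_l(s)=\frac1a\int W\psi_l^*\,d\xi\quad(l<j),\qquad q_j(s)=\frac{\log a}{\log\Lambda}-\zeta.$$
We will keep $q=(q_0,\dots,q_j)$ in the box
$$Q=\{|q_l|\le1/(2j)\text{ for }l<j,\quad |q_j|\le2\sigma\}.$$
Write $\Psi_q=\psi_j+\sum_{l<j}q_l\psi_l$. Uniformly for $q\in Q$, we have $\Psi_q\approx\xi^{-\zeta}$ for small $\xi$, and $|\Psi_q|\le C$ for $\xi\ge1$.

### 4.2 The data

Let $\Gamma$ be smooth, with $0\le\Gamma\le1$, $\Gamma=1$ on $[0,1]$ and $\Gamma=0$ on $[2,\infty)$. For a large number $Y$ and a parameter $q^0\in Q$, put
$$a_0=e^{-Y},\qquad A=a_0^2,\qquad \lambda_0=a_0^{1/(\zeta+q_j^0)}.$$
Define the initial density by (3.1), with $g_0=\Gamma(y/Y)$ and $\lambda=\lambda_0$. Define the initial velocity by
$$w_0=a_0\,\Gamma(y/Y)\Big[\Gamma(y/\lambda_0)\lambda_0^{-\zeta}+\big(1-\Gamma(y/\lambda_0)\big)\Psi_{q^0}(y)\Big].$$
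Then $a(0)=a_0$ and $q(0)=q^0$.

These data have the regularity claimed in Theorem 2. Indeed, $\rho_0$ and $X^n=y^nJ^n$ are smooth functions of $y^n$, and $U_0$ is linear near the origin. For $y\ge2Y$ the fluid is at rest and has constant density.

For the ball, restrict to $y\le3Y$ and impose $w(t,3Y)=0$. The argument below covers both domains.

### 4.3 The bootstrap

Let
$$\eta=\min\{\mu/2,\ db(\gamma-\delta)/p\},\qquad h=(1+y/Y)^{-1},\qquad y_*=\min\{y,Y\}+\lambda.$$
Call a solution *trapped on $[0,S]$* if, on that interval, $q(s)\in Q$ and
$$
\begin{aligned}
&\text{(B1)}\quad |g-g_0|\le Y^{-1}h^{n+1},&\qquad&\text{(B2)}\quad |w|\le y_*^{-p},\\
&\text{(B3)}\quad |a_s/a+\mu|\le\eta,&&\text{(B4)}\quad |W|\le Ka\big((\xi+\Lambda)^{-\zeta-\sigma}+\xi^p\big).
\end{aligned}
$$

**Proposition 6.** *There is $K$ such that the following holds for all sufficiently large $Y$. Each of the solutions above is trapped at $s=0$. If it is trapped on $[0,S]$, then (B1)–(B4) hold there with their right sides halved. Moreover, whenever $q(s)$ lies on a face of $Q$, its derivative points strictly outward across that face.*

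In the proof, constants are independent of $K,Y,q^0,S$ unless marked otherwise. The symbol $o(1)$ refers to $Y\to\infty$ with $K$ fixed, uniformly over all trapped solutions and all times.

**Step 1: the coefficients.** We claim that
$$J\approx y_*^{-b},\quad \rho\approx y_*^{db},\quad R\approx1,\quad |N|\lesssim\omega^nh,\quad D\approx y^2y_*^{p-2},\quad \tau\approx y^{2-n}y_*^{p+n-2}.\tag{4.2}$$
For $y\le Y$ this follows from (B1) and Lemma 4.

Consider $y\ge Y$. Initially, $0\le\theta_y\le y^{n-1}\theta^{k/(d\delta)}$ on $[Y,2Y]$, and $\theta$ is constant beyond $2Y$. Hence $\theta\approx Y^{d\delta b}$ and $J\approx Y^{-b}$ at $t=0$. By (B2) and $J_t=wJ$, the estimate for $J$ persists.

Now integrate $\theta_y=gy^{n-1}J^{-k}$ from $Y$. The part $g_0$ contributes an amount between $0$ and $CY^{d\delta b}$. The part $g-g_0$ contributes $O(Y^{d\delta b-1})$. So $\theta\approx Y^{d\delta b}$ at all times, and (4.2) follows.

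From (B3) and $q\in Q$ we get
$$a_0e^{-(1+\eta)s}\le a\le a_0e^{-\mu s/2},\qquad \Lambda^{\zeta+2\sigma}\le a\le\Lambda^{\zeta-2\sigma}.\tag{4.3}$$
In particular, $\Lambda=o(1)$. Since $\Pi\lesssim a_0^2Y^Cy_*^{p\eta}$, we also have
$$\Pi\le o(1)\min\big\{a_0,\ ae^s(e^sy_*^p)^\eta\big\}.\tag{4.4}$$
On any fixed bounded range of $\xi$, (B4) and (4.3) give, for some $c>0$,
$$(\xi+\Lambda)^p\big(|W|+W^2\big)\le C_K\big(a+\Lambda^{p-6\sigma}\big)\le C_Ka^c.\tag{4.5}$$
This expresses the smallness of inertia in the core.

**Step 2: the intermediate region.** We claim that
$$W/a=\Psi_{q(s)}+o(1)\quad\text{in }C^1_{\rm loc}(0,\infty).\tag{4.6}$$
Take any sequence of trapped solutions with $Y_i\to\infty$, and times $s_i$ in their trapped intervals. Put
$$F_i(s,\xi)=W_i(s_i+s,\xi)/a_i(s_i),\qquad -s_i\le s\le0.$$
By (B3) and (B4),
$$|F_i|\le Ke^{(\mu+\eta)|s|}(\xi^{-\zeta-\sigma}+\xi^p).\tag{4.7}$$

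On compact subsets of $\xi>0$ we have $y/\lambda=\xi/\Lambda\to\infty$. By Lemma 4 and (2.3), $(R,N,B)\to(R_*,N_*,B_*)$ uniformly there, and $e^sD\to D_*\xi^p$ in $C^1$ with respect to $\xi$. The pressure term and the quadratic term in the equation for $F_i$ tend to zero, by (4.4) and (4.5).

On such compact sets, the initial values $F_i(-s_i)$ are multiples of functions $\Psi_{q^0}$ for large $i$. Local parabolic $W^{2,1}_r$ estimates with large $r$, valid up to the initial time, now give compactness. Along a subsequence, $s_i\to s_\infty\in[0,\infty]$, and $F_i$ and $\partial F_i$ converge locally uniformly. The limit $F$ solves $F_s=\mathcal AF$. If $s_\infty<\infty$, then $F(-s_\infty)$ lies in the span of $\psi_0,\dots,\psi_j$. This includes the case $s_\infty=0$.

By (4.7), $\xi^\zeta F(s)$ belongs to $L^2(x^\nu e^{-x}dx)$. Its Laguerre coefficients satisfy
$$c_l'=(j-l-\mu)c_l.$$
To justify this, cut off the test function at $x\approx\varepsilon$ and move all derivatives onto it. The error is $O(\varepsilon^{\nu-\sigma/p})$, which tends to zero. The exponential weight controls infinity.

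Let $l>j$. If $s_\infty<\infty$, then $c_l$ vanishes initially, so $c_l(0)=0$. If $s_\infty=\infty$, then (4.7) gives $|c_l(0)|\le C_{K,l}\,e^{-(1-\eta)|s|}$ for every $s<0$, so again $c_l(0)=0$. Thus $F(0)$ lies in the span of $\psi_0,\dots,\psi_j$. Testing against the $\psi_l^*$ identifies its coefficients and proves (4.6).

Next, test (4.1) against $\psi_l^*$, integrate the second derivative by parts once, and use (4.6). This yields
$$a_s/a=-\mu+o(1),\qquad (q_l)_s=(j-l)q_l+o(1)\quad(l<j).\tag{4.8}$$
The first relation improves (B3). The second gives the outward condition on the faces with $l<j$.

**Step 3: the core.** We first note that $\mathcal P$ obeys the comparison principle for bounded functions on compact time intervals, with no condition at $y=0$ or at infinity. Indeed, as $y\to0$ we have $B\to d>1$ and $N\to0$, so $\mathcal L(y+y^{-1})<0$ near $0$. By (4.2), $e^{C't}(y+y^{-1})$ is then a strict supersolution if $C'$ is large, depending on the solution. It tends to infinity at both ends. Adding a small multiple of it reduces comparison to the usual argument at a first touching point.

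On $\xi\le\xi_0$, with $\xi_0<1$ to be chosen, consider
$$w_\pm=ae^s\Lambda^{-\zeta\mp\sigma}\varphi_\pm(y/\lambda)\approx ae^s(\xi+\Lambda)^{-\zeta\mp\sigma}.$$
Lemmas 4 and 5 give $\mp\mathcal Lw_\pm\ge(c-o(1))\omega^nw_\pm$.

For $y\ge2z_0\lambda$, the functions $w_\pm$ do not depend on $\lambda$. Also, $\lambda_t/\lambda=-w(t,0)/b$. Therefore
$$|\partial_t\log w_\pm|\lesssim e^s+|w(t,0)|\,\mathbf 1_{\{y\le2z_0\lambda\}}.$$
Since $D\approx\omega^2(y+\lambda)^p$, estimate (4.5) gives
$$D\,|\partial_tw_\pm+ww_\pm|\le\big(C\xi_0^p+o(1)\big)\omega^2w_\pm.$$
Now $\omega^2\le\omega^n$, because $n\le2$. So we can fix a small $\xi_0$, independent of $K$, such that
$$\pm\mathcal Pw_\pm\ge\tfrac c2\,\omega^nw_\pm,\qquad \Psi_q\approx\xi^{-\zeta}\qquad\text{for }\xi\le\xi_0.$$

By (4.4), $|\mathcal Pw|\le o(1)\omega^nw_\pm$ in this region. The bounds $w_-\lesssim w\lesssim w_+$ hold at $t=0$ by construction, and at $\xi=\xi_0$ by (4.6). Comparison gives
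$$c\,a(\xi+\Lambda)^{-\zeta+\sigma}\le W\le C\,a(\xi+\Lambda)^{-\zeta-\sigma}\qquad(\xi\le\xi_0).\tag{4.9}$$

**Step 4: the exterior.** Let $\hat y=yh$, and consider $\xi\ge\xi_1$, with $\xi_1$ large and $Y\ge\xi_1$. In this region,
$$y_*\approx\hat y\le Y,\qquad e^s\hat y^p\ge(\xi_1/2)^p,\qquad D\approx\hat y^ph^{-2}.$$
By (4.2) and (B2), every fixed product $f$ of powers of $\hat y$ and $h$ satisfies
$$|D^{-1}\mathcal Pf|\lesssim\hat y^{-p}f.$$
Also, $|D^{-1}\mathcal Pw|\lesssim h^3\hat y^{-p}\Pi$. We use two barriers:
$$w_1=ae^{2s}\hat y^p,\qquad w_2=a_0Y^ph^3\big(\hat y^{-p}-L(1-t)\hat y^{-2p}\big).$$
Since $\mu+\eta\le3/2$, their time derivatives satisfy
$$\partial_tw_1\ge\tfrac12e^sw_1,\qquad \partial_tw_2=La_0Y^ph^3\hat y^{-2p}.$$
Choose first $L$ and then $\xi_1$ large, independently of $K$. We obtain $L(1-t)\hat y^{-p}\le\frac12$ and
$$D^{-1}\mathcal Pw_1\ge\tfrac14e^sw_1,\qquad D^{-1}\mathcal Pw_2\ge a_0Y^ph^3\hat y^{-2p}.$$
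By (4.4), both right sides dominate $|D^{-1}\mathcal Pw|$.

Initially, $|w_0|\lesssim a_0\mathbf 1_{\{y\le2Y\}}$ in this region. At $\xi=\xi_1$, (4.6) gives $|w|\lesssim ae^s\le a_0e^s$. So $|w|\lesssim w_1$ and $|w|\lesssim w_2$ on the parabolic boundary, including the wall if there is one. Comparison gives
$$|W|\lesssim a\xi^p,\qquad |w|\lesssim a_0Y^ph^3\hat y^{-p}\qquad(\xi\ge\xi_1).\tag{4.10}$$

Estimates (4.6), (4.9) and (4.10) prove (B4) with a constant independent of $K$. We fix $K$ larger than twice that constant. Estimates (4.5) and (4.10) give $y_*^p|w|=o(1)$, which improves (B2).

**Step 5: the density gradient.** Fix $y$ and integrate (2.4) in time.

At times when $\xi\le\xi_1$, we have $\tau\lesssim(y+\lambda)^p$, again because $n\le2$. By (4.5) and (4.3),
$$\tau|w|\lesssim a_0^c,\qquad \int_{\{\xi\le\xi_1\}}\tau w^2\,dt\lesssim\int a^c\,ds\lesssim a_0^c.$$
Such times occur only if $y\le\xi_1$, where $h\approx1$.

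The times when $\xi\ge\xi_1$ have total length $O(\hat y^p)$, since $1-t\lesssim\hat y^p$ there. Moreover $\tau\approx\hat y^ph^{n-2}$. So (4.10) gives
$$\tau|w|\lesssim a_0Y^ph^{n+1},\qquad \int_{\{\xi\ge\xi_1\}}\tau w^2\,dt\lesssim a_0^2Y^{2p}h^{n+1}.$$

Finally, $\Pi|g|\lesssim a_0h^{n+1}$. Altogether,
$$|g-g_0|\lesssim Y^Ce^{-cY}h^{n+1},$$
which improves (B1).

**Step 6: the last two faces.** Since $(\log\Lambda)_s=1/p-W(s,0)/b$, we have
$$|\log\Lambda|\,(q_j)_s=(\zeta+q_j)\Big(\frac1p-\frac{W(s,0)}b\Big)-\frac{a_s}a.$$
If $q_j=2\sigma$, then (4.9) gives $W(s,0)\lesssim\Lambda^\sigma=o(1)$, so $(q_j)_s>0$. If $q_j=-2\sigma$, it gives $W(s,0)\gtrsim\Lambda^{-\sigma}\to\infty$, so $(q_j)_s<0$.

It remains to check that the solution is trapped at $s=0$. Conditions (B1), (B2) and (B4) follow from the definition of the data, after enlarging $K$ if necessary. Since $W(0)=a_0\Psi_{q^0}$ on $[1,2]$, testing (4.1) gives (4.8) at $s=0$, and hence (B3). This proves Proposition 6. ∎

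## 5. Proof of Theorems 1 and 2

Fix $K$ and $Y$ as in Proposition 6. For $q^0\in Q$, let $S(q^0)$ be the supremum of the times up to which the solution is trapped. Suppose that $S(q^0)<\infty$ for every $q^0$.

On a bounded trapped interval, (4.3) bounds $\lambda$ from below. Then (4.2) and (B1) bound $\rho$ and $1/\rho$ in $C^\vartheta$, while (B4) and (4.10) bound $u$. So the solution extends beyond $S(q^0)$. By Proposition 6 and continuity, (B1)–(B4) also persist beyond that time. Hence $q(S(q^0))\in\partial Q$.

Every contact with $\partial Q$ is strictly outward. Together with continuous dependence on the data, this shows that $S$ is continuous on $Q$ and vanishes on $\partial Q$. Thus
$$q^0\mapsto q(S(q^0))$$
is a continuous retraction of $Q$ onto $\partial Q$. This contradicts Brouwer's theorem.

Some solution is therefore trapped for all $s\ge0$, that is, for all $t<1$. For this solution,
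$$\lambda=\Lambda(1-t)^{1/p}\to0.$$
The function $\lambda$ is decreasing, because $w(t,0)>0$ by (4.9). By (4.2),
$$\rho\approx y_*^{db},\qquad X\approx y\,y_*^{-b}.$$
These estimates give (1.3) with $\ell=\lambda^{1-b}$, since $db/(1-b)=dn/(\delta\chi-n)$. This proves Theorem 2.

For $d=3$ we have $\delta\chi=3\delta-k$, so $n_*>2$ is equivalent to $k<\min\{1,3\delta-2\}$. This is (1.2), and Theorem 1 follows by taking $n=2$. ∎

## 6. Proof of Theorem 3

Take the unit ball, $d=3$ and $n=2$. Constants may now depend on the data and on $T$.

### Part (a)

Here $k<2$, $\tau=J^{k-1}$, and $\Pi$ is bounded. Put $Z=g+\delta\tau w$, which is bounded initially. By (2.4),
$$Z_t+\delta\Pi Z=\delta\tau\big(\delta\Pi w-(2-k)w^2\big)\le C\tau.$$
Hence
$$g+\delta\tau w\le C+C\int_0^t\tau\,dt'.\tag{6.1}$$

We must bound $J$ from above. Its value at the wall is constant. Since $\theta=(J^2(yJ)_y)^{-\delta}$, the quantity $g$ is a decreasing function of $J_{yy}$ when $y,J,J_y$ are fixed. This also holds at $y=0$, where $g$ is a negative multiple of $J_{yy}$.

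*Case $k\ge1$.* At a point where $J$ attains a new maximum $\hat J$, comparison with a constant gives $g\ge0$. Then (6.1) gives $\hat J^{k-1}w\le C(1+\hat J^{k-1})$, so $w\le C$ there. Thus $\hat J$ stays bounded.

*Case $3\delta-2\le k<1$.* Now $b=2/(3\delta-k)\ge1$. Since $J^{-3}\le\sup\rho$, the function $\tau$ is bounded. So $g+\delta\tau w<K$ for some constant $K$.

The barred profile exists for every $b>0$, and
$$J_\lambda(y)=\lambda^{-b}\bar J(\sqrt K\,y/\lambda)$$
solves (3.1) with $g\equiv K$. The function $\bar J$ decreases and $\bar X=z\bar J$ increases. If $b=1$, then $\bar X$ is also unbounded. Indeed, $\bar\theta_z=z^{1+k}\bar X^{-k}$ gives $\bar\rho\lesssim z^3$ for $z\ge1$, so $\bar X^3=3\int z^2/\bar\rho$ diverges.

It follows that $J_\lambda\to\infty$ uniformly on the ball as $\lambda\to0$. Fix $\lambda$ with $J_\lambda>J$ at $t=0$. At a first touching point we would have $g\ge K$ and $w\ge0$, a contradiction. So $J\le J_\lambda$ on $[0,T)$. ∎

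### Part (b)

The upper bound on $V$ below and estimate (6.5) are three-dimensional analogues of estimates in [7].

Let $\kappa=2-k=\chi-1\in(0,1]$, and set
$$G=\rho_r/\rho,\qquad V=r^{-\kappa}(u+G).$$
We return to Eulerian variables and write a dot for the material derivative. Equations (2.4) and (2.1) become
$$\dot V=-\Pi V+r^{1-\kappa}(\Pi w-\kappa w^2),\tag{6.2}$$
$$u_t+uu_r=\Delta_1u+G\,(u_r+\kappa w-\Pi),\qquad \Delta_1=\partial_r^2+\frac2r\partial_r-\frac2{r^2}.\tag{6.3}$$
Fix $t_1<T$ and let $K=1+\sup_{t\le t_1}\Pi$. The constants below do not depend on $t_1$ or $K$.

Since $\Pi w-\kappa w^2\le\Pi^2/(4\kappa)$, equation (6.2) gives $V\le CK$. Hence $G\le CK-u$.

*Bounds for $u$.* Let $C_1$ be large. At a first point where $u=C_1K$, we have $G<0$ and $\kappa w>\Pi$. Then (6.3) gives $u_t<0$, which is impossible.

Fix $\iota\in(\kappa/2,\kappa)$ and let $f=C_1Kr^{-\iota}$, so that $\Delta_1f<0$. At a first point where $u=-f$,
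$$u_t\ge\frac{\iota f^2}r-(CK+f)\Big(\frac{(\kappa-\iota)f}r+K\Big)\ge\frac fr\big((2\iota-\kappa)f-CK\big)>0.$$
This is also impossible. Therefore
$$|u|\le CKr^{-\iota},\qquad G\le CKr^{-\iota}.$$

*Bounds near the origin.* For a small constant $\varepsilon$, define $r_0$ by $Kr_0^{1-\iota}=\varepsilon$. For $x=r/r_0\le1$, take the new barrier
$$f=r_0^{-1}\big(x-\tfrac14x^{2-\iota}\big).$$
It satisfies $\frac12\le r_0^2f_r\le1$ and $\Delta_1f=-c\,r_0^{-3}x^{-\iota}$. We have $|u|\le f$ at $t=0$ and at $r=0,r_0$.

Suppose $\pm u-f$ has a positive maximum $m$. At that point, since $\Pi\le\varepsilon r_0^{-2}$,
$$0\le\pm(u_r+\kappa w-\Pi)\le3r_0^{-2}+m/r.$$
Then (6.3) gives
$$0\le\pm u_t\le-c\,r_0^{-3}x^{-\iota}-\frac{2m}{r^2}+C\varepsilon\,r_0^{-1}x^{-\iota}\Big(r_0^{-2}+\frac mr\Big)<0,$$
a contradiction. So $|u|\le r/r_0^2$ for $r\le r_0$.

The two bounds on $u$ give $|w|\le Cr_0^{-2}$ and $r^{1-\kappa}|w|\le Cr_0^{-1-\kappa}$ throughout the ball. Returning to (6.2), we find $|V|\le Cr_0^{-3-\kappa}$, and hence
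$$|\partial_r\log\rho|\le Cr_0^{-3-\kappa}r^\kappa.\tag{6.4}$$

If $\rho$ is bounded on $[0,T)$, then so is $K$. By (6.4) and conservation of mass, $\rho$ and $1/\rho$ are bounded and uniformly Lipschitz, and $u$ is bounded. The continuation criterion of Section 2 applies. ∎

### Part (c)

We first prove that
$$\rho\le Cr^{-k}.\tag{6.5}$$
The energy identity bounds
$$\sup_t\int_0^1(\rho u^2+P)r^2dr\qquad\text{and}\qquad\int_0^T\!\!\int_0^1\rho(u_r^2+w^2)r^2\,dr\,dt.$$
Let $\Sigma=(\rho u_r-P)|_{r=1}$ be the normal stress at the wall. Testing the momentum equation against the vector field $x$ then gives $|\int_0^t\Sigma\,dt'|\le C$.

Equation (2.4) can be written as
$$\big(X^k\rho_y+y^2X^{-\kappa}u\big)_t+X^kP_y=-\kappa y^2X^{-\kappa-1}u^2.$$
Integrate it from a particle at radius $r$ to the wall. With $I[f]=r^kf(r)+k\int_r^1fz^{k-1}dz$, we obtain, along the particle path,
$$\frac d{dt}\Big(I[\rho]-\int_r^1\rho uz^k\,dz\Big)+I[P]=\kappa\int_r^1\rho u^2z^{k-1}dz-\Sigma.$$
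Since $k\ge1$, the time integral of the right side is bounded. Also,
$$\Big|\int_r^1\rho uz^k\,dz\Big|\le C\Big(\int_r^1\rho z^{2k-2}dz\Big)^{1/2}\le C\,I[\rho]^{1/2}.$$
Hence $I[\rho]\le C$, which proves (6.5).

By (6.4), the oscillation of $\log\rho$ on $[0,r_1]$ is bounded, where $r_1=r_0^{(3+\kappa)/(1+\kappa)}$. Combining this with (6.5) gives
$$\sup_{t\le t_1}\rho\le Cr_1^{-k}\le CK^{\Theta},\qquad \Theta=\frac{(2-\kappa)(3+\kappa)}{(1-\iota)(1+\kappa)}.$$
As $\iota\downarrow\kappa/2$, the exponent $\Theta$ tends to $2(3+\kappa)/(1+\kappa)<6$. For $\gamma\le7/6$ we can therefore choose $\iota$ so that $(\gamma-1)\Theta<1$. Then
$$K\le1+CK^{(\gamma-1)\Theta}$$
bounds $K$ independently of $t_1$. ∎

## References

1. Y. Cao, H. Li, S. Zhu, *Global spherically symmetric solutions to degenerate compressible Navier–Stokes equations with large data and far field vacuum*, Calc. Var. PDE 63 (2024).
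2. G.-Q. Chen, J. Zhang, S. Zhu, *Global regular solutions of the degenerate compressible Navier–Stokes equations with large initial data of spherical symmetry*, arXiv:2512.18545.
3. X. Huang, W. Meng, X. Zhang, arXiv:2512.15029.
4. Q. Lei, arXiv:2604.18306.
5. G.-Q. Chen, J. Zhang, S. Zhu, arXiv:2605.17121.
6. X. Huang, M. Lei, W. Meng, arXiv:2611.29974.
7. K. Li, *Global strong solutions and large-time behavior for radial compressible Navier–Stokes flow with density-dependent viscosities on a disk and in the plane*, arXiv:2611.27108.
8. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On the implosion of a compressible fluid II*, Ann. of Math. 196 (2022).
9. G.-Q. Chen, L. Liu, S. Zhu, *Development of implosions of solutions to the three-dimensional degenerate compressible Navier–Stokes equations*, arXiv:2603.10141.
10. D. Hoff, J. Smoller, *Non-formation of vacuum states for compressible Navier–Stokes equations*, Comm. Math. Phys. 216 (2001).
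11. X. Huang, B. Li, *Sharp sign criterion for global existence and blow-up of strong solutions with arbitrarily large initial data in the 3D spherically symmetric compressible Navier–Stokes equations*, arXiv:2609.11304.
12. F. Marche, *Derivation of a new two-dimensional viscous shallow water model with varying topography, bottom friction and capillary effects*, Eur. J. Mech. B Fluids 26 (2007).
13. M. A. Herrero, J. J. L. Velázquez, *Explosion de solutions d'équations paraboliques semilinéaires supercritiques*, C. R. Acad. Sci. Paris 319 (1994).
14. F. Merle, H. Zaag, *Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$*, Duke Math. J. 86 (1997).
15. D. Bresch, B. Desjardins, *Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model*, Comm. Math. Phys. 238 (2003).
16. R. Danchin, *A Lagrangian approach for the compressible Navier–Stokes equations*, Ann. Inst. Fourier 64 (2014).
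17. W. Schlag, *Schauder and $L^p$ estimates for parabolic systems via Campanato spaces*, Comm. PDE 21 (1996).
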